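\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\Ocal{{\mathcal O}}
\def\Scal{{\mathcal S}}
\def\ssm{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand\SW{\operatorname{SW}}
\newcommand\sw{\operatorname{sw}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\Int{\operatorname{int}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
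\newtheorem{question}[theorem]{Question}

\title[The Shub--Sullivan theorem in dimension four]{Morse--Smale diffeomorphisms and the failure of\\ the Shub--Sullivan theorem in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shub and Sullivan proved in 1975 that a diffeomorphism of a closed, simply-connected manifold of dimension at least $6$ has a power isotopic to a Morse--Smale diffeomorphism if and only if its eigenvalues on homology are roots of unity. We settle the remaining dimensions: the statement is false in dimension $4$ and true in every other dimension.

More precisely, we construct a Morse--Smale diffeomorphism of $K3\#(S^2\times S^2)$ whose topological isotopy class contains infinitely many smooth isotopy classes, no nonzero power of which has a Morse--Smale representative. In each of these classes a $C^1$-generic diffeomorphism has a horseshoe. The obstruction comes from a relation between the Seiberg--Witten invariants of a diffeomorphism and its trapping regions.
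\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the dynamics that a smooth isotopy class on a $4$-manifold forces on its members. We show that gauge theory can rule out simple dynamics in a class where algebraic topology allows it. We begin by recalling the high-dimensional theory against which this should be measured. Manifolds are connected, and diffeomorphisms and isotopies are $C^\infty$, unless we say otherwise.

\subsection{The Shub--Sullivan theorem}
A diffeomorphism of a closed manifold $M$ is \emph{Morse--Smale} if its nonwandering set consists of finitely many hyperbolic periodic orbits whose stable and unstable manifolds meet transversally. These are the structurally stable diffeomorphisms with finite nonwandering set \cite{PS}. Deciding which isotopy classes contain one is the first case of Shub's problem \cite{Sh1} of finding the simplest dynamics in each class.

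There is a homological restriction. Call $f\in\Diff(M)$ \emph{quasi-unipotent} if all of its eigenvalues on $H_*(M;\CC)$ are roots of unity. Every Morse--Smale diffeomorphism is quasi-unipotent \cite{SS}. For $n\ge 2$ consider the converse, up to powers:
\begin{quote}
$(\mathrm{SS}_n)$\quad \emph{Every quasi-unipotent diffeomorphism of a closed, simply-connected $n$-manifold has a positive power that is isotopic to a Morse--Smale diffeomorphism.}
\end{quote}
Shub--Sullivan \cite{SS} proved $(\mathrm{SS}_n)$ for $n\ge 6$. In those dimensions, whether one needs to pass to a power is decided by a further algebraic invariant, studied by Franks--Shub \cite{FS}. For $n=2,3$ the manifold is a sphere (by the Poincar\'e conjecture when $n=3$), and $(\mathrm{SS}_n)$ holds because orientation-preserving diffeomorphisms are isotopic to the identity, by theorems of Smale and Cerf. This leaves $n=4$ and $n=5$.

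\begin{theorem}[{\bf Dimension four is the only exception}]\label{thm:alldim}
Let $n\ge 2$. Then $(\mathrm{SS}_n)$ holds if and only if $n\neq 4$.
\end{theorem}

The case $n=5$, proved in Section \ref{sec:five}, is an adaptation of the method of Shub--Sullivan. Our main contribution is the case $n=4$.

\subsection{Exotic isotopy classes with no Morse--Smale representative}
The failure of $(\mathrm{SS}_4)$ cannot be repaired by adding any condition on the homotopy class of $f$, or even on its topological isotopy class.

\begin{theorem}[{\bf Counterexamples in dimension four}]\label{thm:main}
Let $X=K3\#(S^2\times S^2)\# k\,\overline{\CC\PP}{}^2$ with $k\ge 0$. There exist pairwise non-isotopic $f_0,f_1,f_2,\ldots\in\Diff(X)$ such that:
\begin{enumerate}
\item the $f_j$ act unipotently on homology and are all topologically isotopic,
\item $f_0$ is Morse--Smale,
\item for $j\ge 1$ and $m\neq 0$, the diffeomorphism $f_j^m$ is not isotopic to a Morse--Smale diffeomorphism.
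\end{enumerate}
\end{theorem}

We prove Theorem \ref{thm:main} at the end of Section \ref{sec:examples}. It has the following consequence for topological entropy, although the lower bound for entropy given by homology is zero.

\begin{corollary}[{\bf Forced horseshoes}]\label{cor:horseshoe}
Let $j\ge 1$ and $m\neq 0$, and let $\mathcal D$ be the component of $f_j^m$ in the group of $C^1$ diffeomorphisms of $X$. The diffeomorphisms with a transverse homoclinic point are open and dense in $\mathcal D$. Every $C^1$ structurally stable element of $\mathcal D$ has positive topological entropy.
\end{corollary}

\begin{proof}
The Morse--Smale condition is $C^1$-open \cite{Pa}, and $C^1$ diffeomorphisms and isotopies can be smoothed. So $\mathcal D$ has no Morse--Smale element. Crovisier \cite{Cr} proved that every $C^1$ diffeomorphism of a closed manifold is a $C^1$ limit of diffeomorphisms that are Morse--Smale or have a transverse homoclinic point. The latter condition is open and implies positive entropy. A structurally stable diffeomorphism has the same entropy as all nearby ones.
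\end{proof}

Part (3) of Theorem \ref{thm:main} is an instance of a general phenomenon. By an \emph{odd basic class} we mean the first Chern class of a spin$^c$ structure whose Seiberg--Witten moduli space has expected dimension zero and whose Seiberg--Witten invariant is odd.

\begin{theorem}[{\bf Abundance of counterexamples}]\label{thm:general}
Let $X'$ be a closed, oriented, simply-connected $4$-manifold with $b^+\ge 3$, $b^-\ge 1$ and a nonzero odd basic class. Let $X=X'\#(S^2\times S^2)$, and let $u$ be any unipotent isometry of $H^2(X;\ZZ)$ with $(u-1)^4\neq 0$. Then $u$ is induced by infinitely many isotopy classes of diffeomorphisms, no nonzero power of which contains a Morse--Smale diffeomorphism.
\end{theorem}

Such a $u$ always exists. Indeed, $H^2(X;\QQ)$ has a $5$-dimensional orthogonal summand containing two hyperbolic planes. That summand has a unipotent isometry with a single Jordan block, and a power of its extension by the identity is integral.

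\subsection{Seiberg--Witten invariants and trapping regions}
Let $X$ be a closed, oriented, simply-connected $4$-manifold with $b^+\ge 3$. Let $\Scal\subset H^2(X;\ZZ)$ be the set of first Chern classes of spin$^c$ structures of expected dimension $-1$. For an orientation-preserving $f\in\Diff(X)$ and $c\in\Scal$, Ruberman \cite{Ru2} defined an isotopy invariant, whose mod $2$ version we write as $\SW(f,c)\in\ZZ/2$; see \S\ref{subsec:sw}. It is not required that $f$ fix $c$.

A \emph{trapping region} for $f$ is a compact, possibly disconnected, smooth submanifold $N$ of codimension zero with $f(N)\subset\Int N$. The following theorem makes no hyperbolicity assumption.

\begin{theorem}[{\bf Trapping region theorem}]\label{thm:trap}
Suppose that $\SW(f,c)\neq 0$, and let $N$ be a trapping region for $f$. Then for each $x\in H_2(\p N;\QQ)$ the sequence $\langle (f^*)^kc,x\rangle$, $k\in\ZZ$, is periodic.
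\end{theorem}

A Morse--Smale diffeomorphism has so many trapping regions that Theorem \ref{thm:trap} turns into a numerical condition on its isotopy class.

\begin{theorem}[{\bf Quadratic growth bound}]\label{thm:growth}
Suppose that $\SW(f,c)\neq 0$ and that $f$ is isotopic to a Morse--Smale diffeomorphism. Then
\[
|c\cdot (f^*)^kc|=O(k^2)\quad\text{as } k\to\infty .
\]
\end{theorem}

In our examples $c\cdot(f^*)^kc$ is a polynomial in $k$ of degree at least $4$.

\begin{remarks}[Related work]
(1) Simplest representatives of mapping classes of simply-connected $4$-manifolds have recently been studied from the point of view of entropy minimization, by Farb--Looijenga \cite{FL2} for K3 surfaces and by Wang--Wilkinson \cite{WW1,WW2} for Kummer classes and for rational surfaces. We know of no earlier use of gauge theory to exclude Morse--Smale dynamics from a smooth isotopy class.

(2) The analysis behind Theorem \ref{thm:trap} is the neck-stretching argument of Kronheimer--Mrowka \cite{KM}. The idea of building a family of metrics by stretching along several disjoint surfaces is taken from Konno \cite{Ko}. Baraglia \cite{Ba1} proved an adjunction inequality for a diffeomorphism that preserves a spin$^c$ structure and the isotopy class of a surface. Here both the spin$^c$ structure and the surface wander.

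(3) The homologically trivial diffeomorphisms of \S\ref{subsec:torelli} are a variant of those of Ruberman \cite{Ru1} and Baraglia--Konno \cite{BK}. In constructing $f_0$ we use the technique of Farb--Looijenga \cite{FL1} of realizing unipotent isometries by smooth fiberwise translations that are the identity near the singular points.
\end{remarks}

\subsection{Outline}
Section \ref{sec:background} collects what we need about filtrations and Seiberg--Witten invariants. In Section \ref{sec:trap} we show that $\SW(f,c)$ vanishes when $f$ displaces a surface on which the whole orbit of $c$ violates the adjunction inequality. We find such surfaces among the iterates of a surface in $\p N$, which gives Theorem \ref{thm:trap}. Section \ref{sec:growth} deduces Theorem \ref{thm:growth} by linear algebra. The examples are built in Section \ref{sec:examples}. Section \ref{sec:five} treats dimension five and uses no gauge theory.

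\section{Background material}\label{sec:background}

\subsection{Filtrations}
We use the Morse--Smale condition through the following notion.

\begin{definition}[{\bf Simple filtration}]
Let $f$ be a diffeomorphism of a closed manifold $M$. A \emph{simple filtration} for $f$ is a chain of trapping regions $\emptyset=N_0\subset N_1\subset\dots\subset N_r=M$ such that for each $i\ge1$, the set of points whose full orbit lies in $N_i\ssm\Int N_{i-1}$ is a single hyperbolic fixed point $z_i$.
\end{definition}

A simple filtration for $f$ is also one for each positive power of $f$. An orbit that passes from one layer $N_i\ssm N_{i-1}$ to another is wandering, so the nonwandering set of $f$ is $\{z_1,\dots,z_r\}$.

\begin{lemma}\label{lem:filtration}
\begin{enumerate}
\item Some positive power of any Morse--Smale diffeomorphism has a simple filtration.
\item A diffeomorphism with a simple filtration is isotopic to a Morse--Smale diffeomorphism.
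\end{enumerate}
\end{lemma}

\begin{proof}
For (1), pass to a power that fixes every periodic point. There are no cycles among these points, so Smale's filtration theorem applies; see \cite{Sm} and \cite[Ch.~2]{Sh2}.

For (2), let $f'$ be $C^1$-close to $f$. The $N_i$ are trapping regions for $f'$. By compactness, a full $f'$-orbit in $N_i\ssm\Int N_{i-1}$ stays close to $z_i$, and by hyperbolicity it is then the fixed point of $f'$ near $z_i$. So the filtration is simple for $f'$. By the Kupka--Smale theorem we can choose $f'$ with transverse stable and unstable manifolds. Then $f'$ is Morse--Smale and isotopic to $f$.
\end{proof}

\subsection{Seiberg--Witten invariants of diffeomorphisms}\label{subsec:sw}
From here through Section \ref{sec:growth}, $X$ is a closed, oriented, simply-connected $4$-manifold with $b^+\ge3$, and diffeomorphisms of $X$ preserve orientation. Put $\Lambda:=H^2(X;\ZZ)$ and $V:=\Lambda\otimes\QQ$. We identify $H_2(X;\ZZ)$ with $\Lambda$ by Poincar\'e duality, so that $f_*=(f^*)^{-1}$. A spin$^c$ structure is determined by its first Chern class, and $\Scal$ is the set of characteristic $c\in\Lambda$ with $c\cdot c=2\chi(X)+3\sigma(X)-4$.

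A \emph{parameter} is a pair $p=(g,\eta)$ consisting of a Riemannian metric and a self-dual $2$-form. It is \emph{regular} for $c\in\Scal$ if the $\eta$-perturbed Seiberg--Witten equations for $(g,c)$ have no solution, reducible or not. A generic parameter is regular for all $c\in\Scal$. If $p$ and $q$ are regular for $c$, then the number mod $2$ of solutions, up to gauge, along a generic path from $p$ to $q$ is independent of the path. We denote it by $\sw_c(p,q)$. It has the following properties; see \cite[\S2]{Ru2} or \cite[\S2]{Ba2}.
\begin{enumerate}
\item[(S1)] $\sw_c(p,q)+\sw_c(q,q')=\sw_c(p,q')$.
\item[(S2)] $\sw_{f^*c}(f^*p,f^*q)=\sw_c(p,q)$ for every diffeomorphism $f$.
\item[(S3)] $\sw_c(p,q)=0$ if $p$ and $q$ are joined by a path of parameters regular for $c$.
\item[(S4)] For given $p$ and $q$, only finitely many $c\in\Scal$ have $\sw_c(p,q)\neq0$.
\end{enumerate}

Let $\Ocal=\{(f^*)^kc: k\in\ZZ\}$ be the orbit of $c\in\Scal$, and let $p$ be regular for each element of $\Ocal$. Then so is $f^*p$, and Ruberman's invariant is
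\begin{equation}\label{eq:defSW}
\SW(f,c):=\sum_{c'\in\Ocal}\sw_{c'}(p,f^*p)\in\ZZ/2 .
\end{equation}
By (S4) the sum is finite, and for given $f$ it is nonzero on only finitely many orbits. The integral versions of the first two parts of the next lemma are in \cite{Ru2}.

\begin{lemma}\label{lem:formal}
\begin{enumerate}
\item $\SW(f,c)$ is independent of $p$ and depends only on the isotopy class of $f$.
\item If $\Ocal$ is infinite then $\SW(f^m,c)=\SW(f,c)$ for all $m\neq0$.
\item $\SW(\psi^{-1}f\psi,\psi^*c)=\SW(f,c)$ for every diffeomorphism $\psi$.
\item If $\varphi^*$ fixes each element of $\Ocal$, then $\SW(f\varphi,c)=\SW(f,c)+\sum_{c'\in\Ocal}\SW(\varphi,c')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (S1), replacing $p$ by $q$ changes \eqref{eq:defSW} by $\sum_{\Ocal}\sw_{c'}(p,q)+\sum_{\Ocal}\sw_{c'}(f^*p,f^*q)$, which is zero by (S2). An isotopy $f_t$ gives a path $f_t^*p$ of parameters regular for $\Ocal$, so (S3) gives isotopy invariance.

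(2) For $m>0$, (S1) and (S2) give
\[
\sw_{c'}(p,(f^*)^mp)=\sum_{j=0}^{m-1}\sw_{(f^*)^{-j}c'}(p,f^*p).
\]
As $c'$ runs over the $f^m$-orbit of $c$, the subscripts on the right run once over $\Ocal$. Likewise $\sw_{c'}(p,(f^*)^{-1}p)=\sw_{f^*c'}(p,f^*p)$, which handles inverses.

(3) Use the parameter $\psi^*p$ and (S2).

(4) The orbit of $c$ under $(f\varphi)^*=\varphi^*f^*$ is $\Ocal$. Now sum the identity $\sw_{c'}(p,\varphi^*f^*p)=\sw_{c'}(p,f^*p)+\sw_{c'}(f^*p,\varphi^*f^*p)$ over $\Ocal$.
\end{proof}

We need two further facts. The first is the standard curvature estimate (see e.g.\ \cite{Le}). If $A$ is the connection on the determinant line bundle in a solution of the \emph{unperturbed} equations for $(g,c)$, and $s$ is the scalar curvature of $g$, then $\int_X|F_A^+|^2\le\frac18\int_Xs^2$. Since $\int_X(|F_A^+|^2-|F_A^-|^2)=4\pi^2\,c\cdot c$, this gives
\begin{equation}\label{eq:estimate}
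\int_X\Big(|F_A|^2-\tfrac14s^2\Big)\le-4\pi^2\,c\cdot c .
\end{equation}
The right-hand side is the same for all $c\in\Scal$.

The second is a special case of the gluing formula of Baraglia--Konno \cite{BK}; see \cite[Prop.~2.4]{Ba2} for this form. Isotope the product of two reflections of $S^2$ so that it is the identity on a ball in $S^2\times S^2$. Extending it by the identity gives a diffeomorphism $\rho$ of $X'\#(S^2\times S^2)$, for any $X'$. It acts as $1$ on $H^2(X')$ and as $-1$ on $H^2(S^2\times S^2)$.

\begin{theorem}[{\bf Baraglia--Konno}]\label{thm:glue}
Let $X'$ be closed, oriented and simply connected with $b^+(X')\ge2$. Let $c\in H^2(X';\ZZ)$ be a characteristic class of expected dimension $0$ on $X'$. Then $c$ has expected dimension $-1$ on $X'\#(S^2\times S^2)$, and $\SW(\rho,c)\neq0$ if and only if $c$ is an odd basic class of $X'$.
\end{theorem}

\section{Displaced surfaces and trapping regions}\label{sec:trap}
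In this section we prove Theorem \ref{thm:trap}.

\subsection{A vanishing theorem}
If $f$ moves a surface $\Sigma$ off itself, then one can travel from a metric to its pullback under $f$ while always keeping a long neck around $\Sigma$ or around $f^{-1}\Sigma$. This has the following consequence.

\begin{proposition}[{\bf Displaced surfaces}]\label{prop:vanish}
Let $f\in\Diff(X)$, and let $\Ocal$ be the orbit of $c\in\Scal$. Let $\Sigma\subset X$ be a disjoint union of closed, connected, oriented, embedded surfaces $\Sigma_1,\dots,\Sigma_L$, all with trivial normal bundle and with the same Euler characteristic $\chi<0$. Assume that $f(\Sigma)\cap\Sigma=\emptyset$ and that
\begin{equation}\label{eq:violate}
\sum_{i=1}^L(c'\cdot\Sigma_i)^2>L\chi^2\quad\text{for all }c'\in\Ocal .
\end{equation}
Then $\SW(f,c)=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: A path of metrics.}
In a thin tubular neighborhood $D^2\times\Sigma$, take the part $C=[0,1]\times S^1\times\Sigma$ lying over an annulus. We can assume that $C$ and $C':=f^{-1}C$ are disjoint. Give $S^1$ length $1$, and give each $\Sigma_i$ a metric of constant curvature and area $1$. Choose a metric $g_0$ on $X$ that is the product metric on $C$. Then choose a metric $g_1$ that equals $g_0$ on $C$ and $f^*g_0$ on $C'$.

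Let $t$ be the coordinate on $[0,1]$, and let $\beta\ge0$ be a nonzero smooth function with compact support in $(0,1)$. For $R>0$ let $\theta=R\beta(t)\,dt^2$, a symmetric tensor on $X$ supported in $C$. Consider the piecewise linear path of metrics with the five vertices
\begin{equation}\label{eq:path}
g_0+\theta,\qquad g_1+\theta,\qquad g_1+\theta+f^*\theta,\qquad g_1+f^*\theta,\qquad f^*(g_0+\theta).
\end{equation}
By the \emph{necks} of a metric on this path we mean $C$ on the first segment, both $C$ and $C'$ on the two middle segments, and $C'$ on the last segment. Each neck is isometric to a product $[0,\ell]\times S^1\times\Sigma$. At least one has length $\ell=\ell_R:=\int_0^1\sqrt{1+R\beta}\,dt$. Outside the necks the metrics do not depend on $R$. So the integral of $\frac14s^2$ outside the necks is at most a constant $B$ that is independent of $R$ and of the point of the path.

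\medskip
\emph{Step 2: For large $R$ there are no solutions along the path.}
Suppose that the unperturbed equations have a solution, with connection $A$, for some $c'\in\Ocal$ and some metric on the path. On a slice $\{\mathrm{pt}\}\times\Sigma_i$ of the neck $C$ we have $s=4\pi\chi$ by Gauss--Bonnet. The integral of $iF_A$ over this slice is $2\pi\,c'\cdot\Sigma_i$. By Cauchy--Schwarz and \eqref{eq:violate}, if the neck has length $\ell$ then
\[
\int_C\Big(|F_A|^2-\tfrac14s^2\Big)\ \ge\ 4\pi^2\ell\sum_{i=1}^L\big((c'\cdot\Sigma_i)^2-\chi^2\big)\ \ge\ 4\pi^2\ell .
\]
The same bound holds for the neck $C'$, because $c'\cdot f^{-1}\Sigma_i=((f^*)^{-1}c')\cdot\Sigma_i$ and $(f^*)^{-1}c'\in\Ocal$. Now \eqref{eq:estimate} gives
\[
4\pi^2\ell_R-B\le-4\pi^2\,c\cdot c .
\]
This inequality does not involve $c'$, and it fails for large $R$.

For such $R$, the path \eqref{eq:path} with zero perturbation joins $p=(g_0+\theta,0)$ to $f^*p$ through parameters that are regular for all of $\Ocal$. By (S3), every term of \eqref{eq:defSW} vanishes.
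\end{proof}

\subsection{Surfaces in the boundary of a trapping region}
Iterating a surface changes its homology class but not its genus. If the surface lies in the boundary of a trapping region, its iterates are also disjoint.

\begin{proof}[Proof of Theorem \ref{thm:trap}]
The second homology of the closed, oriented $3$-manifold $\p N$ is generated by connected, oriented, embedded surfaces. After adding trivial handles these have negative Euler characteristic. A linear combination of periodic sequences is periodic, so it suffices to treat the class of one such surface $S$. Its normal bundle in $X$ is trivial. Put
\[
\chi:=\chi(S),\qquad a_k:=((f^*)^kc)\cdot S\in\ZZ ,
\]
and suppose that $(a_k)_{k\in\ZZ}$ is not periodic.

Let $b=b_2(X)$. The characteristic polynomial of $f^*$ gives a linear recursion of order $b$ for $(a_k)$, which can be run in both directions. Hence the vectors $v_k=(a_k,\dots,a_{k+b-1})\in\ZZ^b$ are pairwise distinct. So the number $m$ of indices $k$ with $|v_k|^2\le2b\chi^2$ is finite. Put $L=(2m+1)b$. Any $L$ consecutive terms of the sequence split into $2m+1$ blocks of length $b$, at least $m+1$ of which have squared norm greater than $2b\chi^2$. Therefore
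\begin{equation}\label{eq:window}
\sum_{k=0}^{L-1}a_{j+k}^2>L\chi^2\quad\text{for all }j\in\ZZ .
\end{equation}

The set $U=N\ssm f(N)$ contains a collar of $\p N$, and its iterates $f^k(U)$ are pairwise disjoint. Choose disjoint parallel copies $S_0,\dots,S_{L-1}$ of $S$ in this collar, and let
\[
\Sigma:=S_0\sqcup f(S_1)\sqcup\dots\sqcup f^{L-1}(S_{L-1}).
\]
The surfaces $\Sigma$ and $f(\Sigma)$ both meet $f^k(U)$ only when $1\le k\le L-1$, and there they equal $f^k(S_k)$ and $f^k(S_{k-1})$ respectively. So $f(\Sigma)\cap\Sigma=\emptyset$. Since $((f^*)^jc)\cdot f^k(S_k)=a_{j+k}$, the inequality \eqref{eq:window} is the hypothesis \eqref{eq:violate}. Proposition \ref{prop:vanish} gives $\SW(f,c)=0$, a contradiction.
\end{proof}

\section{The homology flag of a Morse--Smale diffeomorphism}\label{sec:growth}
Our goal in this section is Theorem \ref{thm:growth}. We have no control over the number of periodic points or over their order in a filtration. We therefore extract from a filtration only a flag in $V$, and give an argument that applies to every invariant flag.

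\subsection{The flag of a filtration}

\begin{lemma}\label{lem:flag}
Let $F\in\Diff(X)$ be Morse--Smale with a simple filtration $(N_i)$. Let $V_i\subset V$ be the image of $H_2(N_i;\QQ)$. Then:
\begin{enumerate}
\item $F_*V_i=V_i$ and $\dim V_i/V_{i-1}\le1$,
\item every element of $V_i\cap V_i^\perp$ comes from $H_2(\p N_i;\QQ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $F_*V_i\subset V_i$, with equality since $F_*$ is invertible. Hence $V_i$ is also the image of $H_2(B_i;\QQ)$, where $B_i$ is the increasing union $\bigcup_{k\ge0}F^{-k}(N_i)$. This set is open. Every forward orbit converges to one of the fixed points $z_j$, and it enters $N_i$ precisely when $j\le i$. Thus $B_i\ssm B_{i-1}=W^s(z_i)$. This stable manifold is closed in $B_i$, and it is a smoothly embedded Euclidean space because $F$ is Morse--Smale \cite[\S I.2]{Sm}. By excision and the Thom isomorphism, $H_*(B_i,B_{i-1};\QQ)$ has total dimension one. The exact sequence of the pair proves (1).

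(2) Let $x\in V_i\cap V_i^\perp$ be the image of $y\in H_2(N_i;\QQ)$. Then $y$ has zero intersection number with all of $H_2(N_i;\QQ)$. By Lefschetz duality $y$ maps to zero in $H_2(N_i,\p N_i;\QQ)$, so it comes from the boundary.
\end{proof}

\subsection{Nilpotent endomorphisms preserving a flag}

\begin{lemma}\label{lem:linear}
Let $0=V_0\subset\dots\subset V_r=V$ be subspaces, and let $\nu$ be a skew-adjoint endomorphism of $V$ with $\nu V_i\subset V_{i-1}$ for all $i\ge 1$. Put
\[
D:=\bigcap_{i=0}^r\,(V_i+V_i^\perp).
\]
Then $\nu D\subset D$, and $x\cdot\nu y=0$ for all $x,y\in D$.
\end{lemma}

\begin{proof}
The first assertion holds because $\nu$ preserves each $V_i$ and each $V_i^\perp$. For the second, choose $x_i,y_i\in V_i$ with $x-x_i$ and $y-y_i$ in $V_i^\perp$. Then $x_0=y_0=0$, while $x_r=x$ and $y_r=y$. The differences $\xi=x_i-x_{i-1}$ and $\eta=y_i-y_{i-1}$ lie in $V_{i-1}^\perp$. Since $\nu y_i$ and $\nu x_{i-1}$ lie in $V_{i-1}$,
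\[
x_i\cdot\nu y_i-x_{i-1}\cdot\nu y_{i-1}=\xi\cdot\nu y_i+x_{i-1}\cdot\nu\eta=\xi\cdot\nu y_i-(\nu x_{i-1})\cdot\eta=0 .
\]
Summing over $i$ gives $x\cdot\nu y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
By isotopy invariance we can assume that $f$ is Morse--Smale. There is nothing to prove if the orbit $\Ocal$ of $c$ is finite, so assume that it is infinite.

Choose $m>0$ such that $F=f^m$ has a simple filtration, and let $(V_i)$ be the flag of Lemma \ref{lem:flag}. By part (1) of that lemma the eigenvalues of $F^*$ are rational. They are also algebraic units, so they equal $\pm1$. After doubling $m$, the isometry $F^*$ is unipotent. Then $\nu:=\log F^*$ is skew-adjoint and $\nu V_i\subset V_{i-1}$.

Let $c'\in\Ocal$. By Lemma \ref{lem:formal}(2), $\SW(F,c')=\SW(f,c)\neq0$. If $x\in V_i\cap V_i^\perp$, then Theorem \ref{thm:trap} and Lemma \ref{lem:flag}(2) show that
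\[
k\mapsto(\exp(k\nu)c')\cdot x
\]
is periodic on $\ZZ$. It is a polynomial, so it is constant, and $(\nu c')\cdot x=0$. Thus $\nu c'$ lies in $(V_i\cap V_i^\perp)^\perp=V_i+V_i^\perp$ for every $i$; that is, $\nu c'\in D$. For $j\ge3$, Lemma \ref{lem:linear} now gives
\[
c\cdot\nu^jc'=-(\nu c)\cdot\nu(\nu^{j-2}c')=0 .
\]
Taking $c'=(f^*)^lc$ with $0\le l<m$, we conclude that $c\cdot(f^*)^{mk+l}c=c\cdot\exp(k\nu)c'$ is a polynomial in $k$ of degree at most $2$.
\end{proof}

\section{Construction of the examples}\label{sec:examples}

\subsection{Isotopy classes that violate the growth bound}\label{subsec:torelli}
Let $X=X'\#(S^2\times S^2)$ and $u$ be as in Theorem \ref{thm:general}, and let $c_0\neq0$ be an odd basic class of $X'$. We use two classical results. By Wall's theorem \cite{Wa}, which applies because $X'$ is simply connected and indefinite, every isometry of $\Lambda=H^2(X;\ZZ)$ is induced by an orientation-preserving diffeomorphism. By Borel's density theorem \cite{Bo}, the special orthogonal group of a nondegenerate indefinite lattice of rank at least $3$ is Zariski dense in the corresponding complex special orthogonal group.

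\begin{lemma}\label{lem:torelli}
There is a diffeomorphism $\varphi$ of $X$ with $\varphi^*=1$ and $\SW(\varphi,c_0)\neq0$.
\end{lemma}

\begin{proof}
By Borel density, $c_0$ has infinite orbit under the isometries of $H^2(X';\ZZ)$. There are only finitely many basic classes, so some isometry $a$ takes $c_0$ to a class that is not basic. Choose $\psi\in\Diff(X)$ with $\psi^*=a\oplus1$, and put $\varphi=\rho\circ(\psi\rho\psi^{-1})$. Both factors act on $\Lambda$ as $1\oplus(-1)$, so both fix $c_0$, and $\varphi^*=1$. By Lemma \ref{lem:formal}(3),(4) and Theorem \ref{thm:glue},
\[
\SW(\varphi,c_0)=\SW(\rho,c_0)+\SW(\rho,ac_0)=1+0.\qedhere
\]
\end{proof}

We will conjugate $\varphi$ into general position with respect to $u$. Let $T$ be the finite set of $c\in\Scal$ with $\SW(\varphi,c)\neq0$. Put $\nu=\log u$, so that $\nu^4\neq0$, and choose a nonzero $e\in\Lambda$ fixed by $u$.

\begin{lemma}\label{lem:generic}
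For every finite set $E\subset\ZZ$ there is an $a\in\SO(\Lambda)$ such that:
\begin{enumerate}
\item[(i)] $(ac_0)\cdot\nu^4(ac_0)\neq0$,
\item[(ii)] $e\cdot ac'\neq e\cdot ac_0$ for all $c'\in T\ssm\{c_0\}$,
\item[(iii)] $e\cdot ac_0\notin E$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are finitely many Zariski-open conditions on the irreducible variety $G=\SO(\Lambda\otimes\CC)$. By Borel density it suffices to see that each holds somewhere on $G$.

If $y\neq0$, the differences $ay-a'y$ with $a,a'\in G$ span a nonzero invariant subspace, hence all of $\Lambda\otimes\CC$. So $a\mapsto e\cdot ay$ is not constant. This takes care of (ii) and (iii).

The space of self-adjoint endomorphisms of $\Lambda\otimes\CC$ is the sum of two non-isomorphic irreducible $G$-modules, the scalars and the traceless endomorphisms. The rank one maps $P_a(x)=(x\cdot ac_0)\,ac_0$ span a submodule that is not contained in the scalars, so it contains all the traceless ones. If $\operatorname{tr}(\nu^4P_a)=(ac_0)\cdot\nu^4(ac_0)$ vanished for all $a\in G$, the self-adjoint map $\nu^4$ would therefore be a scalar. But it is nilpotent and nonzero.
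\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $f_0$ be any diffeomorphism with $f_0^*=u$. Suppose that $f_0,\dots,f_{j-1}$, all inducing $u$, have been constructed. The function $c\mapsto e\cdot c$ is constant on $u$-orbits, so the set
\[
E=\{e\cdot c:\ c\in\Scal,\ \SW(f_i,c)\neq0\text{ for some }i<j\}
\]
is finite. Take $a$ as in Lemma \ref{lem:generic} and $\psi$ with $\psi^*=a$. Put
\[
c=ac_0,\qquad\varphi'=\psi^{-1}\varphi\psi,\qquad f_j=f_0\circ\varphi'.
\]
Then $f_j^*=u$. By (iii), $\SW(f_i,c)=0$ for all $i<j$. By Lemma \ref{lem:formal}(3), the classes on which $\SW(\varphi',\cdot)$ is nonzero are those in $aT$. By (ii), the only one of these in the $u$-orbit of $c$ is $c$ itself. Lemma \ref{lem:formal}(4) therefore gives $\SW(f_j,c)=1$. In particular, $f_j$ is not isotopic to any of $f_0,\dots,f_{j-1}$.

By (i), the polynomial $k\mapsto c\cdot u^kc=c\cdot\exp(k\nu)c$ has degree at least $4$. So the orbit of $c$ is infinite, and $\SW(f_j^m,c)=1$ for every $m\neq0$. The polynomial $k\mapsto c\cdot u^{mk}c$ also has degree at least $4$. By Theorem \ref{thm:growth}, $f_j^m$ is not isotopic to a Morse--Smale diffeomorphism.
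\end{proof}

\subsection{A Morse--Smale model from fiberwise translations}
It remains to show that a large Jordan block is not in itself an obstruction. We compose three fiberwise translations of the $4$-torus, each cut off near the points of order two, and pass to the Kummer surface.

\begin{proposition}\label{prop:kummer}
Let $Z$ be any closed, oriented $4$-manifold. Then $X=K3\#Z$ has an orientation-preserving Morse--Smale diffeomorphism that acts on $H^2(X;\QQ)$ by a unipotent map with a Jordan block of size $5$.
\end{proposition}

\begin{proof}
\emph{Step 1: The translations.}
Let $\TT=\RR/\ZZ$. Choose a smooth map $\sigma:\TT\to\TT$ of degree $2$ with $\sigma(-x)=-\sigma(x)$ that is zero near $0$ and near $\frac12$. Let $J\subset\TT\ssm\{0,\frac12\}$ be its support. Define a diffeomorphism of $\TT^4$ by
\[
\tau(x_1,x_2,x_3,x_4)=\big(x_1,\ x_2+\sigma(x_1),\ x_3+\sigma(x_2),\ x_4+\sigma(x_3)\big).
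\]
It commutes with $-1$. It is the identity outside the set $Y$ of points having some coordinate in $J$, and so it preserves $Y$.

Let $\phi_t$ be the flow of $-\sin(2\pi x)\,\p_x$ on $\TT$. The compact set $J'=\bigcup_{0\le t\le1}\phi_{-t}(J)$ misses $0$ and $\frac12$. Let $Q$ be a union of disjoint round open balls about the sixteen fixed points of $-1$, so small that no point of $\overline Q$ has a coordinate in $J'$. The K3 manifold is obtained from $X^\circ=(\TT^4\ssm Q)/\pm1$ by gluing in sixteen disk bundles along copies of $\RR\PP^3$. Forming the connected sum with $Z$ inside one of them, we get $X^\circ\subset X$. The map $\tau$ descends to $X^\circ$ and extends by the identity to $X$.

By Mayer--Vietoris, $H_2(X;\QQ)$ is the direct sum of $H_2(X^\circ;\QQ)=\wedge^2H_1(\TT^4;\QQ)$ and a subspace on which $\tau$ acts trivially. On $H_1(\TT^4;\QQ)$ the map $\tau$ is unipotent with one Jordan block. Its second exterior power has blocks of sizes $5$ and $1$. It thus suffices to isotope $\tau$ to a diffeomorphism with a simple filtration.

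\medskip
\emph{Step 2: A Lyapunov function.}
The function $w(x)=-\cos2\pi x$ strictly decreases along the nonconstant orbits of $\phi_t$. So $\delta:=\min_J(w\circ\phi_{-1}-w)$ is positive. Fix $0<\eps<\min(\frac12,\frac\delta4)$, and put
\[
h(x)=\sum_{i=1}^4\eps^{i-1}w(x_i).
\]
The negative gradient flow of $h$ for the metric $2\pi\sum\eps^{i-1}dx_i^2$ is $\phi_t$ in each coordinate. Both $h$ and this metric descend to $X^\circ$, where $h$ has no critical points. Extend them to a metric on $X$ and a Morse function $h$ on $X$ with distinct critical values. Let $\Phi_t$ be the negative gradient flow, and put $F=\tau\circ\Phi_1$. We claim that
\begin{equation}\label{eq:lyap}
h(F(x))<h(x)\quad\text{whenever $x$ is not a critical point of $h$.}
\end{equation}

Let $y=\Phi_1(x)$. If $y\notin Y/\pm1$ then $F(x)=y$, and \eqref{eq:lyap} is clear. Otherwise, let $i$ be the least index with $y_i\in J$. The backward orbit of $y$ under the coordinatewise flow has its $i$th coordinate in $J'$ for unit time. So it stays in $X^\circ$ and is the $\Phi$-trajectory from $y$ back to $x$. It follows that $h(x)-h(y)\ge\eps^{i-1}\delta$. On the other hand $\tau$ does not change $y_1,\dots,y_i$, so
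\[
h(\tau y)-h(y)\le2\sum_{j>i}\eps^{j-1}\le4\eps^i<\eps^{i-1}\delta .
\]
This proves \eqref{eq:lyap}.

Near each critical point $F=\Phi_1$, so these are hyperbolic fixed points. By \eqref{eq:lyap}, the sublevel sets of $h$ at regular values are trapping regions, and the $\alpha$- and $\omega$-limit sets of every orbit consist of critical points. Choose one regular value between each two consecutive critical values. A full orbit in one of the resulting layers tends to the same critical point in both directions. Then $h$ is constant on it, so it is that critical point. This is a simple filtration, and Lemma \ref{lem:filtration}(2) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first write $X=X'\#(S^2\times S^2)$ with $X'$ as in Theorem \ref{thm:general}. The canonical class of a K\"ahler surface with $b^+>1$ is an odd basic class. For $k\ge1$ we can thus take for $X'$ the $k$-fold blowup of a K3 surface. For $k=0$ take the elliptic surface $E(2)_3$, obtained from an elliptic K3 surface by one logarithmic transform of multiplicity $3$. Its canonical class is twice the class of the reduced multiple fiber, hence nonzero. By a theorem of Gompf \cite{Go}, $E(2)_3\#(S^2\times S^2)$ is diffeomorphic to $K3\#(S^2\times S^2)$.

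Let $f_0$ be given by Proposition \ref{prop:kummer}. Then $u=f_0^*$ is unipotent and $(u-1)^4\neq0$. The proof of Theorem \ref{thm:general}, started at $f_0$, gives $f_1,f_2,\dots$ satisfying (3). Finally, orientation-preserving homeomorphisms of a closed, simply-connected $4$-manifold that agree on $H^2$ are topologically isotopic. This is the theorem of Perron and Quinn; see \cite{GGHKP}.
\end{proof}

\section{Dimension five}\label{sec:five}
In this section we prove $(\mathrm{SS}_5)$. As in \cite{SS}, we make the geometric intersections of $f$ with a handle decomposition agree with the algebraic ones. In dimension five only handles of index $2$ and $3$ matter, and the Whitney trick is just available for them.

Let $h$ be a Morse function on a closed manifold $M$, with critical points $z_1,\dots,z_r$ and $h(z_1)<\dots<h(z_r)$. Let $\Phi_t$ be the downward flow of a gradient-like vector field in the sense of \cite{Mi}. Write $W_i^u$ and $W_i^s$ for the unstable and stable manifolds of $z_i$.

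\begin{lemma}\label{lem:triangular}
Suppose that $f\in\Diff(M)$ is the identity near each $z_i$, that $f(W_i^u)\cap W_i^s=\{z_i\}$, and that $f(W_i^u)\cap W_j^s=\emptyset$ for $i<j$. Then $f$ is isotopic to a Morse--Smale diffeomorphism.
\end{lemma}

\begin{proof}
Let $N_i$ be a regular sublevel set whose critical points are $z_1,\dots,z_i$, and let $P_i=M\ssm\Int N_{i-1}$. As $t\to\infty$ the compact sets $\Phi_t(N_i)$ and $\Phi_{-t}(P_i)$ decrease to
\[
K_i=\bigcup_{j\le i}W_j^u\quad\text{and}\quad K_i^*=\bigcup_{j\ge i}W_j^s
\]
respectively. By hypothesis $f(K_i)\cap K_{i+1}^*=\emptyset$ and $f(K_i)\cap K_i^*=\{z_i\}$. So for large $t$ the set $f\Phi_t(N_i)$ misses $\Phi_{-t}(P_{i+1})$, and it meets $\Phi_{-t}(P_i)$ only in a neighborhood of $z_i$ on which $f$ is the identity.

Put $F=\Phi_t\circ f\circ\Phi_t$. The first property says that $F(N_i)\subset\Int N_i$. The second shows that $F(x)=\Phi_{2t}(x)$ whenever $x\in N_i$ and $F(x)\in P_i$. So a full $F$-orbit in $N_i\cap P_i$ is an orbit of $\Phi_{2t}$, and hence is the hyperbolic fixed point $z_i$. Now apply Lemma \ref{lem:filtration}(2).
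\end{proof}

\begin{proposition}\label{prop:five}
The statement $(\mathrm{SS}_5)$ holds.
\end{proposition}

\begin{proof}
Let $f$ be a quasi-unipotent diffeomorphism of a closed, simply-connected $5$-manifold $M$. After passing to a power, $f$ preserves orientation, is unipotent on $H_*(M;\QQ)$, and is the identity on the torsion of $H_2(M;\ZZ)$.

\medskip
\emph{Step 1: Choosing the handles.}
By handle trading \cite[Thm.~8.1]{Mi}, $M$ has a self-indexing Morse function with one minimum, one maximum, and all other critical points of index $2$ or $3$. Let $\p:C_3\to C_2$ be the Morse differential. Its cokernel is $H_2(M;\ZZ)$ and its kernel is $H_3(M;\ZZ)$.

The preimage in $C_2$ of the torsion subgroup is a direct summand. So $f_*$ lifts to an endomorphism $A$ of $C_2$ that is the identity on this summand. Then $A$ is unipotent and $A\p=\p$. Choose an ordered basis of $C_2$ in which $A$ is \emph{unitriangular}, meaning that it adds to each basis vector a combination of earlier ones. Choose an ordered basis of $C_3$ that begins with a basis of $\ker\p$ in which $f_*$ is unitriangular. By handle slides \cite[Thm.~7.6]{Mi} we can assume that these bases are given by the oriented unstable manifolds. Keeping the vector field, perturb the critical values so that they increase in the order of the bases.

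Let $K$ be the union of the $W_i^u$ of index at most $2$, and let $K^*$ be the union of the $W_i^s$ of index at least $3$. These are disjoint wedges of $2$-spheres, and the inclusion $K\subset M\ssm K^*$ is a homotopy equivalence. Thus
\[
C_2=H_2(K)=H_2(M\ssm K^*),\qquad C_3=H_3(M,K)=H_3(M,M\ssm K^*).
\]

\medskip
\emph{Step 2: Realizing the chain map.}
Isotope $f$ so that it is the identity near $z_1$ and $z_r$. All later isotopies are supported away from these two points. By general position we can assume that $f(K)\cap K^*=\emptyset$. Then $f$ induces a chain map $(A_2,A_3)$ on $C_3\to C_2$. Its matrix entries are the intersection numbers of $f(W_i^u)$ with $W_j^s$, for $z_i$ and $z_j$ of equal index.

Let $z_i$ have index $2$ and $z_j$ have index $3$. Pushing a finger of $f(W_i^u)$ along an arc and across $W_j^s$ adds a linking sphere of $W_j^s$, of either sign, to the class of $f(W_i^u)$. This changes $A_2[W_i^u]$ by $\pm\p[W_j^u]$ and leaves the other columns of $A_2$ alone. Since $A-A_2$ takes values in $\p C_3$, finitely many such isotopies achieve $A_2=A$. Then $\p A_3=A\p=\p$, so $A_3-1$ takes values in $\ker\p$. Since $A_3=f_*$ on $\ker\p$, the map $A_3$ is unitriangular as well.

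\medskip
\emph{Step 3: Removing excess intersections in index $2$.}
Let $P=M\ssm(K^*\cup\{z_1\})$, a simply-connected $5$-manifold. The union $W$ of the $W_j^s$ of index $2$ is a cooriented $3$-dimensional submanifold, closed in $P$. Its complement $P\ssm W=W_1^s\ssm\{z_1\}\cong\RR^5\ssm\{0\}$ is simply connected. Make the oriented surface $f(K)\ssm\{z_1\}$ transverse to $W$; the intersection is then finite.

The hypotheses of the Whitney trick \cite[Thm.~6.6]{Mi} hold: the dimensions are $2$ and $3$, and both $P$ and $P\ssm W$ are simply connected. So any two points of opposite sign in $f(W_i^u)\cap W_j^s$ can be cancelled by an isotopy with compact support in $P$. As $A$ is unitriangular, we reach the situation that, for index $2$, the set $f(W_i^u)\cap W_j^s$ is empty if $i<j$ and is one positive transverse point if $i=j$.

\medskip
\emph{Step 4: Fixing the critical points of index $2$.}
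Let $z_i$ have index $2$, and let $y\in W_i^u$ be the point with $f(y)\in W_i^s$. Choose a germ of a diffeomorphism $\beta:(M,z_i)\to(M,f(y))$ taking $W_i^s$ to $W_i^s$ and $W_i^u$ to $f(W_i^u)$, with their orientations. It preserves the orientation of $M$ because the intersection is positive. The germ $\alpha=f^{-1}\beta:(M,z_i)\to(M,y)$ preserves the oriented manifold $W_i^u$.

By the disk theorem for pairs, $\alpha$ extends to a diffeomorphism that preserves $W_i^u$ and is isotopic to the identity, with support near an arc in $W_i^u$. Likewise $\beta$ extends to one that preserves $W_i^s$, with support near an arc in $W_i^s$. We take the support of $\alpha$ disjoint from $f^{-1}(K^*)$ and from $K\ssm W_i^u$, and the support of $\beta$ disjoint from $K^*$ and from $W\ssm W_i^s$. We take both disjoint from the other critical points. Then $\beta^{-1}f\alpha$ is the identity near $z_i$ and retains the properties obtained so far. Do this for each critical point of index $2$.

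\medskip
\emph{Step 5: Index $3$.}
Steps 3 and 4 did not change $f^{-1}$ near $K^*$. Now carry out these two steps for $f^{-1}$ and $-h$. This exchanges the roles of $K$ and $K^*$, and the relevant intersection numbers are the entries of the unitriangular map $A_3$. This time $f$ is unchanged near $K$, so nothing is lost in index $2$.

The hypotheses of Lemma \ref{lem:triangular} now hold for pairs of critical points both of index $2$ or both of index $3$. They hold for all other pairs because $f(K)\cap K^*=\emptyset$ and $f$ is the identity near $z_1$ and $z_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alldim}]
The cases $n\le3$ and $n\ge6$ were recalled in the introduction. Proposition \ref{prop:five} is the case $n=5$, and the diffeomorphism $f_1$ of Theorem \ref{thm:main} is a counterexample for $n=4$.
\end{proof}

Our obstruction depends on the smooth isotopy class, needs an infinite orbit in $H^2$, and sees the dynamics only through trapping regions. It therefore does not answer the following.

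\begin{question}
On a closed, simply-connected $4$-manifold, does every quasi-unipotent diffeomorphism have a power that is \emph{homotopic} to a Morse--Smale diffeomorphism? Does every homologically trivial one have a power that is isotopic to one? Does \emph{every} diffeomorphism isotopic to $f_1$ have positive topological entropy?
\end{question}

\end{document}
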